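\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\e}{\mathbf e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pf}[1]{\noindent{\bf Proof of #1:}}

\begin{document}

\title[Semilinear wave equations and trapping]{Global existence and blow-up for semilinear wave equations exterior to trapping obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In dimensions $n\ge4$, we determine the obstacles outside of which every quadratic system $\Box u=Q(u')$ has global solutions for small localized data. They are exactly those whose cutoff resolvent is polynomially bounded on the real axis. We also give smooth obstacles with connected exterior for which the scalar equation $\Box u=(\p_tu)^2$ blows up from data that are supported in a fixed ball and arbitrarily small in $C^\infty$.
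\end{abstract}

\maketitle

\section{Introduction}

This paper determines how much trapping is compatible with small data global existence for quadratic semilinear wave equations. Throughout, $n\ge4$, the obstacle $\K\subset\R^n$ is smooth and compact, and $\Omega=\R^n\setminus\K$ is connected. We study
\begin{equation}\label{main}
\begin{cases}
\Box u=Q(u'),\quad (t,x)\in\R_+\times\Omega,\\
u(t,x)=0\quad\text{for }x\in\p\Omega,\\
u(0,\cdot)=f,\quad \p_tu(0,\cdot)=g.
\end{cases}
\end{equation}
The unknown may be vector valued, and each component of $Q$ is a quadratic form in $u'=(\p_tu,\nabla u)$ with constant real coefficients.

We call $f,g\in C^\infty(\overline\Omega)$ \emph{compatible} if all the functions $\p_t^ku(0,\cdot)$ computed from the equation vanish on $\p\Omega$. Such data, if compactly supported, give a unique local smooth solution; see \cite{KSS1}. We write $Z$ for the vector fields $\p_t$, $\p_k$, $x_i\p_j-x_j\p_i$, and $\|Z^{\le k}u\|$ for $\sum_{|\alpha|\le k}\|Z^\alpha u\|$.

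Let $A=-\Delta$ with Dirichlet conditions and let $R(\lambda)=(A-\lambda^2)^{-1}$, $\Im\lambda>0$. It is classical that for $\chi\in C_c^\infty(\R^n)$ the operator $\chi R(\lambda)\chi$ on $L^2(\Omega)$ extends continuously to $\Im\lambda\ge0$, including $\lambda=0$; see \cite{Vainberg,Burq}. Our condition on $\K$ is that for every $\chi$ there be a $C$ with
\begin{equation}\label{P}
\|\chi R(\lambda)\chi\|\le C\lambda^C,\qquad\lambda\ge1 .
\end{equation}
It holds for nontrapping obstacles, and for some trapping ones \cite{Ikawa}. In general only an exponential bound is available \cite{Burq}.

\begin{theorem}\label{GE}
Assume \eqref{P} and let $s>1/2$. There is an $N$, and for each $Q$ an $\eps>0$, such that \eqref{main} has a unique global smooth solution for all compatible data with
\begin{equation}\label{small}
\|\la x\ra^sZ^{\le N+1}f\|_{L^2(\Omega)}+\|\la x\ra^sZ^{\le N}g\|_{L^2(\Omega)}\le\eps .
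\end{equation}
\end{theorem}

Say that \eqref{main} has \emph{small data blow-up} if there are compatible data $(f_j,g_j)$, supported in a fixed ball and tending to zero in $C^\infty(\overline\Omega)$, none of which has a global smooth solution. One system shows that \eqref{P} cannot be weakened.

\begin{theorem}\label{system}
If \eqref{P} fails, then small data blow-up occurs for
\begin{equation}\label{sys}
\begin{cases}
\Box u_1=(\p_tu_1)^2-|\nabla u_1|^2,\\
\Box u_2=(\p_tu_1)^2,\\
\Box u_3=(\p_tu_2)^2+|u_3'|^2 .
\end{cases}
\end{equation}
Thus the conclusion of Theorem \ref{GE} is equivalent to \eqref{P}.
\end{theorem}

Trapping also destroys global existence for a single equation. Our example is a ball placed inside a spherical shell with a small hole.

\begin{theorem}\label{scalar}
There are $\theta_0>0$ and a dense $G_\delta$ set of $r_0\in(1,2)$ with the following property. If $\K$ coincides with
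$$\{|x|\le r_0\}\cup\{r_0+1\le|x|\le r_0+2\}$$
outside the cone $\{|x/|x|-\e_n|<\theta_0\}$, then small data blow-up occurs for $\Box u=(\p_tu)^2$.
\end{theorem}

For nontrapping obstacles, global existence in all dimensions $n\ge4$ is due to Metcalfe \cite{Metcalfe}. He extended results of Shibata and Tsutsumi \cite{ST} and Hayashi \cite{Hayashi} by the method of Keel, Smith and Sogge \cite{KSS2}. His theorem requires fewer derivatives than \eqref{small}, and no weight. Metcalfe and Sogge \cite{MS2} treated quasilinear systems, with stronger weights than ours. They observed that their argument tolerates local energy decay with a finite loss of derivatives; see also \cite{MS1,HM}. Theorem \ref{GE} is a form of that observation in which the hypothesis has been reduced to the necessary one.

The main new results are Theorems \ref{system} and \ref{scalar}. Keir \cite{Keir} suggested that stable trapping should cause nonlinear instability. Growth of higher norms has been observed numerically for a cubic equation \cite{BCPS}, and proved by Kehle and Moschidis \cite{KM} for a quasilinear equation on Schwarzschild--AdS. We know of no earlier proof that trapping causes small data blow-up for \eqref{main}. We do not decide whether $\Box u=(\p_tu)^2$ has small data blow-up for \emph{every} obstacle violating \eqref{P}.

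In the proof of Theorem \ref{scalar}, a small trapped wave amplifies a pulse of much higher frequency which bounces between the two spheres. The pulse eventually focuses, and a positive test function, in the tradition of John \cite{John}, shows that the solution cannot pass the focus. Amplification along periodic rays is known for linear equations with periodic coefficients \cite{CR}, and Anderson and Zbarsky \cite{AZ} used geometric optics to prove instability of traveling waves. As in Grenier's method \cite{Grenier}, we need both an accurate approximate solution and a sharp bound for the linearized growth.

Sections 2 and 3 contain the linear estimates. Theorems \ref{GE} and \ref{system} are proved in Sections 4 and 5. The trapped wave is constructed in Section 6, and Theorem \ref{scalar} is proved in Section 7.

\section{Main estimates in free space}

In Sections 2--5, the norms $L^pL^q=L^p_tL^q_x$ are taken over $0\le t\le T$, and constants are independent of $T$. We use two known estimates. The first is the weighted Sobolev inequality
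\begin{equation}\label{sob}
|h(x)|\lesssim|x|^{-(n-1)/2}\|Z^{\le(n+2)/2}h\|_{L^2(||y|-|x||<1)},\qquad|x|\ge2 .
\end{equation}
The second says that if $\Box v=F+G$ in $[0,T]\times\R^n$, with $G$ supported in $|x|\le3$, then
\begin{equation}\label{KSS}
\|v'\|_{L^\infty L^2}+\|\la x\ra^{-(n-1)/4}v'\|_{L^2L^2}\lesssim\|v'(0)\|_2+\|F\|_{L^1L^2}+\|G\|_{L^2L^2}.
\end{equation}
See \cite[Section 2]{Metcalfe} and \cite[Section 2]{HM}. The next lemma is a variant of \cite[Lemma 5.1]{MS2}.

\begin{lemma}\label{freeL1}
If $\Box v=G$ in $\R^{1+n}$ and $v=0$ for $t\le0$, then for each $R$
$$\|v\|_{L^1L^1(|x|<R)}\lesssim\|\la x\ra^{-(n-1)/2}\p^{\le n}G\|_{L^1L^1}.$$
\end{lemma}

\pf{Lemma \ref{freeL1}} By stationary phase, the part of the operator $|D|^{-1}\sin(t|D|)(1-\Delta)^{-\lfloor n/2\rfloor}$ at dyadic frequency $\nu$ has kernel
$$O\big(\nu^{n-1}\la\nu\ra^{1-n}\la\nu x\ra^{-(n-1)/2}\la\nu(t-|x|)\ra^{-2}\big).$$
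Integrate in $t$ and sum over $\nu$. Since $n-2>(n-1)/2$, the result is $O(\la x\ra^{-(n-1)/2})$. Now apply Duhamel's formula. \qed

\begin{lemma}\label{annulus}
Let $1\le a<b<c$, and let $\phi\in\bigcap_{j\le2}C^j([0,T];H^{2-j}(|x|>1))$. Then
$$\|\p^{\le1}\phi\|_{L^2L^2(b<|x|<c)}\lesssim\|\phi'\|_{L^\infty L^2}+\|\Box\phi\|_{L^1L^2}+\|\phi\|_{L^2L^2(a<|x|<b)}.$$
\end{lemma}

\pf{Lemma \ref{annulus}} We may take $\phi$ real. With $X=\nabla\varrho\cdot\nabla+\frac12\Delta\varrho$, the Morawetz identity reads
\begin{equation}\label{mor}
\frac d{dt}\int\phi_tX\phi+\int\Big(\nabla^2\varrho(\nabla\phi,\nabla\phi)-\frac14(\Delta^2\varrho)\phi^2\Big)=\int\Box\phi\,X\phi .
\end{equation}
Take $\varrho$ radial with $\varrho'(r)=\beta(r)r/\la r\ra$, where $\beta$ increases smoothly from $0$ to $1$ on $[a,(a+b)/2]$. Then $\varrho$ is convex, and $\|X\phi\|_2\lesssim\|\nabla\phi\|_2$ by Hardy's inequality. For $r\ge(a+b)/2$ we have $\nabla^2\varrho\ge\la r\ra^{-3}$ and $-\Delta^2\varrho\ge15\la r\ra^{-7}$. This gives the bound for $\phi$ and $\nabla\phi$ on $(a+b)/2<|x|<c+1$. The bound for $\phi_t$ follows on multiplying $\Box\phi$ by $\chi\phi$, with $\chi$ supported in this annulus. \qed

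\section{Main estimates in the exterior domain}

In Sections 3--5 we rescale so that $\K\subset\{|x|<1\}$, and we set $B_R=\Omega\cap\{|x|<R\}$. For $0<h\le1$ and a fixed time, put
$$\|F\|_{k,h}=\sum_{|\alpha|\le k}\|(h\p_{t,x})^\alpha F\|_{L^2(\Omega)}.$$
If $w$ vanishes on $\p\Omega$, elliptic regularity gives
\begin{equation}\label{ell}
\|w'\|_{k,h}\lesssim\sum_{j\le k}\|(h\p_t)^jw'\|_2+h\|\Box w\|_{k-1,h}.
\end{equation}

In the rest of this section $w$ is smooth, has bounded support in $x$, vanishes on $\p\Omega$ and for $t\le0$, and solves $\Box w=F$. We first show that trapping costs no derivatives away from the obstacle. For the resolvent, this phenomenon is known from \cite{CV}.

\begin{proposition}\label{far}
For any obstacle and any $N$,
\begin{multline*}
\|Z^{\le N}w'\|_{L^\infty L^2}+\|\la x\ra^{-(n-1)/4}Z^{\le N}w'\|_{L^2L^2(|x|>3)}\\
\lesssim\|Z^{\le N}F\|_{L^1L^2\cap L^\infty L^2}+\|w\|_{L^2L^2(B_2)}.
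\end{multline*}
\end{proposition}

\pf{Proposition \ref{far}} The energy inequality for $\p_t^jw$ and \eqref{ell} bound $\|\p^{\le N}w'\|_{L^\infty L^2}$. Choose $1=a_0<\dots<a_{N+1}=2$. Apply Lemma \ref{annulus} to $\p^\alpha w$ with radii $a_j,a_{j+1},3$, successively for $|\alpha|=j=0,\dots,N$. The last term at each step is controlled by the previous step. This bounds $\|\p^{\le N+1}w\|_{L^2L^2(2<|x|<3)}$. Finally, apply \eqref{KSS} to $\beta Z^\alpha w$, where $\beta=0$ for $|x|\le2$ and $\beta=1$ for $|x|\ge3$, with $G=-[\Delta,\beta]Z^\alpha w$. \qed

\begin{lemma}\label{vodev}
Let $\chi=1$ on $|x|\le3$ and $\Gamma(\lambda)=1+\|\chi R(\lambda)\chi\|$. For $\lambda,\lambda'$ in the closed upper half plane with $|\lambda-\lambda'|\le1$,
$$\|\chi(R(\lambda)-R(\lambda'))\chi\|\lesssim|\lambda-\lambda'|\la\lambda\ra^2\Gamma(\lambda)\Gamma(\lambda').$$
\end{lemma}

\pf{Lemma \ref{vodev}} By continuity we may assume $\Im\lambda,\Im\lambda'>0$. Let $\beta=0$ for $|x|\le1$ and $\beta=1$ for $|x|\ge2$, and let $R_0$ be the free resolvent. Then $\beta R=R_0(\beta-[\Delta,\beta]R)$ and $R\beta=(\beta+R[\Delta,\beta])R_0$. These give Vodev's identity \cite{Vodev}:
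\begin{multline*}
R(\lambda)-R(\lambda')=(\lambda^2-\lambda'^2)R(\lambda)(1-\beta^2)R(\lambda')\\
+(\beta+R(\lambda)[\Delta,\beta])(R_0(\lambda)-R_0(\lambda'))(\beta-[\Delta,\beta]R(\lambda')).
\end{multline*}
Interior elliptic estimates and duality bound $[\Delta,\beta]R\chi$ and $\chi R[\Delta,\beta]$ by $C\la\lambda\ra\Gamma$. Moreover $\chi R_0\chi$ is uniformly Lipschitz, because $\|\chi|D|^{-1}\sin(t|D|)\chi\|\lesssim\la t\ra^{1-n}$ and $n\ge4$. \qed

\begin{proposition}\label{near}
If \eqref{P} holds, there is a $D$ such that for every $k$
$$\|\p^{\le k}w\|_{L^1L^\infty(B_5)}\lesssim\|\la x\ra^{-(n-1)/2}\p^{\le k+D}F\|_{L^1L^1}.$$
\end{proposition}

\pf{Proposition \ref{near}} Take $\chi=1$ on $|x|\le6$, and for $t\ge0$ set
$$S(t)=\int_0^t\frac{\tau^{d-1}e^{-\tau}}{(d-1)!}\,\chi\frac{\sin((t-\tau)\sqrt A)}{\sqrt A}\chi\,d\tau .$$
The Fourier transform of $S(t)f$ is $(1-i\lambda)^{-d}\chi R(\lambda)\chi f$. For $d$ large it belongs to $H^1(\R;L^2)$, by \eqref{P} and Lemma \ref{vodev}. Plancherel's theorem and the Schwarz inequality give $\int_0^\infty\|S(t)f\|_2\,dt\lesssim\|f\|_2$.

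If $F$ is supported in $|x|\le2$, then $\chi w=S*(1+\p_t)^dF$, so
$$\|\chi\p_t^jw\|_{L^1L^2}\lesssim\|\p_t^{\le j+d}F\|_{L^1L^2}.$$
Local elliptic regularity and Sobolev embedding prove the proposition in this case. In general, let $\beta$ be as in the proof of Lemma \ref{vodev}, and let $v$ be the forward solution of $\Box v=\beta F$ in free space. Then $\Box(w-\beta v)=(1-\beta^2)F+[\Delta,\beta]v$ is supported in $|x|\le2$. Apply the first case to $w-\beta v$, and Lemma \ref{freeL1} to the derivatives of $v$. \qed

\section{Global existence under a polynomial resolvent bound}

\pf{Theorem \ref{GE}} Take $N$ even with $N/2\ge D+n+1$. By finite propagation speed we may truncate the data and assume that they have compact support. Local existence theory and the energy inequality on cones of unit height give a solution for $0\le t\le1$, with
\begin{equation}\label{local}
\|\la x\ra^sZ^{\le N}\p^{\le1}u(t)\|_2\lesssim\eps .
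\end{equation}
For $T$ less than the lifespan, set
\begin{align*}
E&=\|Z^{\le N}u'\|_{L^\infty L^2}+\|\la x\ra^{-(n-1)/4}Z^{\le N}u'\|_{L^2L^2(|x|>3)},\\
P&=\|\p^{\le N/2+1}u\|_{L^1L^\infty(B_5)}.
\end{align*}
We have $|Z^{\le N}Q(u')|\lesssim|Z^{\le N/2}u'|\,|Z^{\le N}u'|$. On $B_5$ we place the two factors in $L^1L^\infty$ and $L^\infty L^2$. Outside $B_5$ we use the weighted norm in $E$ for both, applying \eqref{sob} on annuli of unit width. Together with Sobolev embedding, this gives
$$\|Z^{\le N}Q(u')\|_{L^1L^2\cap L^\infty L^2}+\|\la x\ra^{-(n-1)/2}\p^{\le N}Q(u')\|_{L^1L^1}\lesssim E(E+P).$$

Let $w=\vartheta(t)u$, where $\vartheta=0$ near $t\le0$ and $\vartheta=1$ for $t\ge1$. By \eqref{local}, the term $[\Box,\vartheta]u$ is $O(\eps)$ in these same norms. Here we use that $\la x\ra^{-(n-1)/2-s}\in L^2$. Also $\|u\|_{L^2L^2(B_2)}^2\lesssim EP$ by Hardy's inequality. Propositions \ref{near} and \ref{far} therefore yield
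$$P\lesssim\eps+E(E+P),\qquad E\lesssim\eps+E(E+P)+(EP)^{1/2}.$$
Hence $E+P\lesssim\eps+(E+P)^2$. For small $\eps$, continuity in $T$ gives $E+P\lesssim\eps$ throughout the lifespan, so the solution is global. \qed

\section{Blow-up when the resolvent bound fails}

We first convert the failure of \eqref{P} into quasimodes. A related statement for resonances is in \cite{Stefanov}.

\begin{lemma}\label{quasi}
If \eqref{P} fails, then along a sequence $\lambda\to\infty$ there are real functions $\phi\in\bigcap_kD(A^k)$, supported in $|x|\le4$, such that for every $k$
$$\|\phi\|_2=1,\qquad\|A^k\phi\|_2\lesssim\lambda^{2k},\qquad\|A^k(A-\lambda^2)\phi\|_2=O(\lambda^{-\infty}).$$
\end{lemma}

\pf{Lemma \ref{quasi}} There are a cutoff $\chi$ as in Lemma \ref{vodev}, supported in some ball $|x|<c$, and a sequence along which $\Gamma=\Gamma(\lambda)$ grows faster than every power of $\lambda$. For $\lambda'=\lambda+i(\lambda^2\Gamma)^{-1}$, Lemma \ref{vodev} gives $\Gamma(\lambda')\gtrsim\Gamma$, and the spectral theorem gives $\|R(\lambda')\|\le\lambda\Gamma$. So for a suitable unit vector $f$, the function $\psi=\Gamma^{-1}R(\lambda')\chi f$ satisfies
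$$\|\chi\psi\|_2\gtrsim1,\qquad\|\psi\|_2\lesssim\lambda,\qquad\|(A-\lambda^2)\psi\|_2\lesssim\Gamma^{-1}.$$
Apply Lemma \ref{annulus} to $e^{i\lambda t}\psi$ with $T=\Gamma$. We get
$$\lambda\|\psi\|_{L^2(b<|x|<c)}+\|\nabla\psi\|_{L^2(b<|x|<c)}\lesssim\lambda^2\Gamma^{-1/2}+\|\psi\|_{L^2(a<|x|<b)}.$$
Iterating with radii increasing from $1$ to $2$ gives $\|\psi\|_{H^1(2<|x|<c)}=O(\lambda^{-\infty})$. Cut $\psi$ off in $2<|x|<3$, take its real or imaginary part, and normalize. This proves the case $k=0$.

Now apply $\varsigma(\sqrt A/\lambda)$, where $\varsigma$ is real and even, $\hat\varsigma\in C_c^\infty(-1,1)$ and $\varsigma(1)=1$. This enlarges the support by at most $1/\lambda$ and gives the bounds for all $k$. Since $|\varsigma(\tau)-1|\lesssim|\tau^2-1|$, it changes the $L^2$ norm by only $O(\lambda^{-\infty})$. \qed

\smallskip
\pf{Theorem \ref{system}} It suffices to find, for each $N$, data which tend to zero in $C^N$ and have no global solution. Let $\eps=\lambda^{-M}$, with $M$ fixed and large compared with $N$ and $n$. Put $T=\eps^{-3}$ and $v=\eps\cos(t\sqrt A)\phi$. By the spectral theorem, $v=\eps\phi\cos\lambda t+O(\lambda^{-\infty})$ in $C^1$ for $|t|\le T+1$.

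Nirenberg's substitution (see \cite{Klainerman}) shows that $u_1=-\log(1-v)$ solves the first equation of \eqref{sys}. Solve the other two on $[-1,0]$, starting from zero, with right sides multiplied by a cutoff which is $0$ near $t=-1$ and $1$ near $t=0$. At $t=0$ we obtain compatible data, supported in $|x|\le6$, which tend to zero in $C^N$. Suppose that the solution exists up to time $T+1$.

Let $y(t)=\int u_2\phi\,dx$. Since $\|u_2(t)\|_2\lesssim\la t\ra^2$, we have
$$y''+\lambda^2y=F+O(\lambda^{-\infty}),\qquad F(t)=\int\frac{\eps^2\lambda^2\phi^3\sin^2\lambda t}{(1-\eps\phi\cos\lambda t)^2}\,dx=O(1).$$
Pairing $t$ with $t+\pi/\lambda$, we see that the mean of $F\cos\lambda t$ over a period equals the mean of
$$\int\frac{2\eps^3\lambda^2\phi^4\sin^2\lambda t\cos^2\lambda t}{(1-\eps^2\phi^2\cos^2\lambda t)^2}\,dx .$$
This is at least $\frac14\eps^3\lambda^2\int\phi^4\gtrsim\eps^3\lambda^2$. The function $J=y'\cos\lambda t+\lambda y\sin\lambda t$ has derivative $(y''+\lambda^2y)\cos\lambda t$. Hence
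\begin{equation}\label{Jlarge}
J\gtrsim\lambda^2\quad\text{on }[T,T+1].
\end{equation}

On the other hand, let $\Psi=\vartheta(t)d(x)$. Here $\vartheta\ge0$ is a fixed bump function translated to $(T,T+1)$, and $d\in C_c^\infty(\overline\Omega)$ is comparable on $B_5$ to the distance to $\p\Omega$. Multiply the third equation by $\Psi^2$ and integrate by parts once:
$$\iint\Psi^2\big((\p_tu_2)^2+|u_3'|^2\big)\le2\iint|\Psi||\Psi'||u_3'|\le\iint\big(\Psi^2|u_3'|^2+|\Psi'|^2\big).$$
Thus $\|\Psi\p_tu_2\|_{L^2L^2}\lesssim1$. Since $\|\phi/d\|_2\lesssim\lambda$ by Hardy's inequality, $\|y'\|_{L^2(I)}\lesssim\lambda$ on an interval $I$ of fixed length. Integrate $J$ against a bump function supported in $I$, substitute $\lambda y=-y''/\lambda+O(1/\lambda)$, and integrate by parts. The result is $O(\lambda)$, which contradicts \eqref{Jlarge}. \qed

\section{A trapped wave which amplifies radial rays}

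From now on $\K$ is as in Theorem \ref{scalar}. Of the earlier results we use only \eqref{mor} and \eqref{ell}. In the cavity $\mathcal S=\{r_0\le|x|\le r_0+1\}$ we write $x=r\omega$ and $r=r_0+y$, with $0\le y\le1$. Let $D_a$ be the set of $\omega\in S^{n-1}$ within distance $a$ of $\pm\e_1$. For a large frequency $\lambda$ we set
$$a=\lambda^{-1/8},\qquad\eta=a^{1/6}.$$
We also put $\nu=(n-1)/2$ and $c_n=(n-1)(n-3)/4$.

\begin{lemma}\label{modes}
For small $\theta_0$ and a dense $G_\delta$ set of $r_0$, the following holds along a sequence $\lambda\to\infty$ in $\pi\mathbb N$. There are $\psi_1=Y(\omega)R(y)$ and $\psi_2$ in $C^\infty(\overline\Omega)$, supported in $\mathcal S$ and vanishing on $\p\Omega$, such that
\begin{enumerate}
\item $|\p^\alpha\psi_1|+|\p_\omega^\alpha Y|+\|\p^\alpha\psi_2\|_2\lesssim\lambda^{|\alpha|}$;
\item $(A-\lambda^2)\psi_1$ and $(A-4\lambda^2)\psi_2-\psi_1^2$ are $O(\lambda^{-\infty})$ in every $H^k$;
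\item $Y(\e_1)$ and $\max|Y|$ equal $1+O(\lambda^{-\infty})$, and $|Y|\lesssim a$ outside $D_a$;
\item $R$ is real, $|R|\lesssim1$, and $\int_0^1R(y)\cos\lambda y\,dy=1$.
\end{enumerate}
\end{lemma}

\pf{Lemma \ref{modes}} We work in the closed cavity and cut off near the hole at the end.

\emph{The radial factor.} On spherical harmonics of degree $\ell$, the Dirichlet Laplacian of $\mathcal S$ is conjugate by $r^\nu$ to $H_\ell=-\p_y^2+\Lambda_\ell r^{-2}$, where $\Lambda_\ell=\ell(\ell+n-2)+c_n$. If $\Lambda_\ell=O(\mu)$, the Liouville--Green approximation shows that the solution of $H_\ell f=\mu^2f$ with $f(0)=0$, $f'(0)=\mu$ is
\begin{equation}\label{LG}
f=\sin\big(\mu y-\Theta_\ell(\mu)s(y)\big)+O(\mu^{-1}),
\end{equation}
where
$$\Theta_\ell(\mu)=\frac{\Lambda_\ell}{2\mu r_0(r_0+1)},\qquad s(y)=\frac{(r_0+1)y}{r_0+y}.$$
Note that $s$ increases from $0$ to $1$.

Let $\mathcal O_j$ be the set of $r_0\in(1,2)$ for which there are $\ell$ and $\lambda\in\pi\mathbb N$ with
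$$\lambda>j,\qquad|\Theta_\ell(\lambda)-\pi|<1,\qquad\operatorname{dist}(\lambda^2,\operatorname{spec}H_\ell)<e^{-\lambda}.$$
This set is open. It is also dense. Indeed, given $r_0$ and a large $\lambda\in\pi\mathbb N$, we can choose $\ell$ with $\Theta_\ell(\lambda)=\pi+O(\lambda^{-1/2})$. By \eqref{LG}, $f(1)$ then changes sign as $r_0$ varies by $O(\lambda^{-1/2})$.

Fix $r_0\in\bigcap_j\mathcal O_j$. Along the resulting sequence $\ell\sim\lambda^{1/2}$, and \eqref{LG} forces $\Theta_\ell(\lambda)=\pi+O(\lambda^{-1})$. The eigenfunction $f$ satisfies
$$\int_0^1r^{-\nu}f\cos\lambda y\,dy=-\frac12\int_0^1r^{-\nu}\sin(\pi s(y))\,dy+O(\lambda^{-1}),$$
which stays away from zero. So a bounded multiple $R$ of $r^{-\nu}f$ satisfies (4).

\emph{The angular factor.} Let $Y_0$ be the mean over $0\le\theta\le1/100$ of the harmonic polynomials $(x_1+ix_2\cos\theta+ix_3\sin\theta)^\ell$. On the unit sphere, the linear form has squared modulus
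$$1-(x_2\sin\theta-x_3\cos\theta)^2-x_4^2-\dots-x_n^2 .$$
Hence $|Y_0|\le1=Y_0(\e_1)$, and $|Y_0|\lesssim(\ell^{1/2}a)^{-1}\lesssim a$ outside $D_a$.

Put $z=x_1+ix_2$, and write $Y_0=\sum_m Y^{(m)}$, where $Y^{(m)}$ has weight $m$ under $z\mapsto e^{i\gamma}z$. The linear form equals $z\cos^2(\theta/2)+\bar z\sin^2(\theta/2)+ix_3\sin\theta$. Replace $(z,\bar z)$ by $(\zeta z,\bar z/\zeta)$ and apply Cauchy's inequality on $|\zeta|=1/2$. This gives $|Y^{(m)}|\le2^m(0.52)^\ell$. Since $2^{3/4}\cdot0.52<1$, the harmonic $Y=\sum_{m\ge3\ell/4}Y^{(m)}$ differs from $Y_0$ by $O(e^{-c\ell})$, and so satisfies (3).

\emph{The second harmonic.} All weights in $Y^2$ are at least $3\ell/2$. Its spherical harmonic components therefore have degrees $\ell'\in[3\ell/2,2\ell]$. Since
$$\frac{\Lambda_{2\ell}}{4\Lambda_\ell}=1-\frac{n-2}{2\ell}+O(\ell^{-2}),$$
these degrees satisfy $9\pi/8-o(1)\le\Theta_{\ell'}(2\lambda)\le2\pi-c/\ell$. By \eqref{LG}, $H_{\ell'}$ has no eigenvalue $\mu^2$ with $|\mu-2\lambda|<c'/\ell$. We can thus solve $(-\Delta-4\lambda^2)\psi_2=Y^2R^2$ with Dirichlet conditions in $\mathcal S$, one degree at a time, with $\|\psi_2\|_2\lesssim1$. The bounds in (1) follow from Bernstein's inequality, the equation for $f$, and elliptic regularity.

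\emph{The cutoff.} Both $Y$ and the components of $Y^2$ are polynomials of degree at most $2\ell$, divisible by $z^{\lceil3\ell/4\rceil}$. They are $O(\ell^C)$ on the unit ball, so their coefficients are $O(C^\ell)$. If $\theta_0$ is small, they are therefore $O(e^{-\ell})$, with all derivatives, where $|\omega-\e_n|\le3\theta_0$. Multiplying $Y$ and $\psi_2$ by a cutoff which vanishes for $|\omega-\e_n|\le2\theta_0$ completes the proof. \qed

\smallskip
Put $V=\Re(e^{i\lambda t}\psi_1)$, and extend $R$ and $r$ to even $2$-periodic functions of $y$. Then
\begin{equation}\label{cobound}
V=\Re\big(Ye^{i\lambda(t-y)}\big)+(\p_t+\p_y)\alpha,
\end{equation}
where
$$\alpha=\Re\Big(Ye^{i\lambda(t-y)}\int_0^y(e^{i\lambda y'}R(y')-1)\,dy'\Big).$$
By (4) and because $\lambda\in\pi\mathbb N$, the function $\alpha$ is $2$-periodic in $y$. It is bounded and has Lipschitz constant $O(\lambda)$. Thus $V$ has mean $1+O(\lambda^{-\infty})$ along the reflected ray $y=t$, $\omega=\e_1$.

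We shall show that no wave sees an appreciably larger mean. This requires a standard type of nonconcentration estimate.

\begin{lemma}\label{helm}
Let $E\in\R$ and $(-\Delta_\omega-E)f=g$ on $D_{1/2}$, and put $\NN=\|f\|_2+\la E\ra^{-1/2}\|g\|_2$. Then
$$\|\nabla f\|_{L^2(D_{1/3})}\lesssim\la E_+\ra^{1/2}\NN,\qquad\|f\|_{L^2(D_{2a})}\lesssim\eta\NN .$$
\end{lemma}

\pf{Lemma \ref{helm}} The first bound follows on multiplying the equation by $\chi^2\bar f$. If $E\le1/a$, it implies the second by Hardy's inequality.

Let $E>1/a=b^{-3}$, and consider the cap about $\e_1$. After cutting off, we may assume that $f$ is supported in this cap, still with $\|g\|_2\lesssim E^{1/2}\NN$. The function $\varrho=(b^2+|\omega-\e_1|^2)^{1/2}$ on the sphere satisfies $|\nabla^j\varrho|\lesssim b^{1-j}$ for $j\ge1$. Its Hessian is at least $-1$ everywhere, and at least $c/b$ where $|\omega-\e_1|\le2b$. The stationary form of \eqref{mor} gives
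$$b^{-1}\|\nabla f\|_{L^2(D_{2b})}^2\lesssim(E+b^{-3}+b^{-1}E^{1/2})\NN^2\lesssim E\NN^2 .$$
Multiplying the equation by $\chi\bar f$, where $\chi$ is now a cutoff at scale $b$, we get
$$E\|f\|_{L^2(D_b)}^2\lesssim(bE+b^{-2}+E^{1/2})\NN^2\lesssim bE\NN^2 .$$
Since $b=\eta^2$ and $2a<b$, the lemma follows. \qed

\begin{proposition}\label{average}
Let $I$ be an interval of length $\lambda^3$, and let $\phi$ be smooth, real, of finite energy, and zero on $I\times\p\Omega$. Then
\begin{equation}\label{avA}
\frac1{|I|}\int_I\|\psi_1\phi_t\|_2\,dt\lesssim\sup_I\big(\eta\|\phi'\|_2+\eta\lambda^2\|\Box\phi\|_2+\lambda^{-2}\|\phi_{tt}\|_2\big).
\end{equation}
If $\Box\phi=0$, then also
\begin{equation}\label{avB}
\frac1{|I|}\int_I\int_\Omega V\phi_t^2\,dx\,dt\le\Big(\frac12+C\eta\Big)\|\phi'\|_2^2 .
\end{equation}
\end{proposition}

\pf{Proposition \ref{average}} Let $\vartheta\in C_c^\infty(I)$ equal $1$ except within $\lambda^2$ of the endpoints, with $0\le\vartheta\le1$ and $|\vartheta^{(j)}|\lesssim\lambda^{-2j}$. Let $\chi(\omega)$ be a cutoff which equals $1$ on $D_a$ and is supported in $D_{2a}$. The end intervals and the region $\omega\notin D_a$ make acceptable contributions to both estimates. So we consider $\Phi=\vartheta r^\nu\phi$, with norms taken in $L^2(\R\times[0,1]\times D_{1/2})$. The wave operator becomes $\mathcal P=\p_t^2-\p_y^2-r^{-2}(\Delta_\omega-c_n)$, and
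$$\NN:=\|\Phi_t\|+\lambda^2\|\mathcal P\Phi\|\lesssim|I|^{1/2}\sup_I\big(\|\phi'\|_2+\lambda^2\|\Box\phi\|_2\big).$$

Take the Fourier transform in $t$. Then expand in the Dirichlet eigenfunctions of $r^2(\tau^2+\p_y^2)-c_n$, which is self-adjoint in $L^2(r^{-2}dy)$. On the component with eigenvalue $E$, the operator $r^2\mathcal P$ acts as $-\Delta_\omega-E$. Write $\Phi=\Phi_1+\Phi_2$, where $\Phi_2$ consists of the components with $|\tau|>\lambda^2\la E\ra^{1/2}$. Lemma \ref{helm} gives
\begin{equation}\label{Phi1}
\|1_{D_{2a}}\p_t\Phi_1\|\lesssim\eta\NN .
\end{equation}
Since $\|\p_t\Phi_2\|\lesssim\lambda^{-2}\|\Phi_{tt}\|$, we obtain \eqref{avA}.

For $\Phi_2$, the first part of Lemma \ref{helm} gives
$$\|\Phi_2\|+\|1_{D_{1/3}}\nabla_\omega\Phi_2\|+\|\mathcal P\Phi_2\|\lesssim\lambda^{-2}\NN .$$
Since $|E|\le\tau^2$ on its components, we also have $\|\p_t\Phi_2\|+\|\p_y\Phi_2\|\lesssim\NN$. Extend $\Phi_2$ to an odd function of $y\in\R/2\mathbb Z$, and set $p=(\p_t-\p_y)\Phi_2$. Write $\approx$ for equality up to $O(\lambda^{-1}\NN^2)$. Let $B$ be supported over $D_{2a}$, with Lipschitz norm $O(\lambda)$. Multiplying $\mathcal P\Phi_2$ by $B\Phi_2$ and by $Bp$, and integrating by parts, we find
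$$\int B\big((\p_t\Phi_2)^2-(\p_y\Phi_2)^2\big)\approx0,\qquad\int(B_t+B_y)p^2\approx0 .$$
If $B$ is even in $y$, the first relation gives $\int Bp^2\approx2\int B(\p_t\Phi_2)^2$. Using the second with $B=\chi\alpha$, and then \eqref{cobound}, we get
$$2\int\chi V(\p_t\Phi_2)^2\approx\int\chi\Re(Ye^{i\lambda(t-y)})p^2\le\max|Y|\int\chi p^2\approx2\int\chi(\p_t\Phi_2)^2 .$$
In view of \eqref{Phi1}, this shows that $\int\chi V\Phi_t^2\le\|\Phi_t\|^2+C\eta\NN^2$.

It remains to check that a free wave with $\|\phi'\|_2=1$ satisfies
$$\int_I\|\phi_t\|_{L^2(\mathcal S)}^2\,dt\le\big(\tfrac12+C\lambda^{-1}\big)|I| .$$
The spectral part of $\phi$ where $\sqrt A\le1/\lambda$ has $\|\phi_t\|_{L^2(\mathcal S)}\lesssim\|\nabla\phi_t\|_2\le1/\lambda$. The other part has $\|\phi\|_2\le\lambda$, so the integral over $I$ of $\|\phi_t\|_2^2-\|\nabla\phi\|_2^2=\p_t\la\phi,\phi_t\ra$ is $O(\lambda)$. This proves \eqref{avB}. \qed

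\begin{proposition}\label{pump}
Fix $M\ge n+4$, $C_0$ and $J$. Let $\delta=\lambda^{-M}$ and $\delta^{-1}\le T\le C_0\delta^{-1}\log\lambda$. There is a smooth real function $v$ on $[-1,T+1]\times\overline\Omega$, vanishing on $\p\Omega$ and for $|x|>t+5$, such that for all $\alpha$ and $k$
\begin{equation}\label{vbounds}
|\p^\alpha v'|\lesssim\delta\lambda^{|\alpha|},\qquad|v_t-\delta V|\lesssim\delta/\lambda,\qquad\|\Box v-v_t^2\|_{k,1/\lambda}\lesssim\lambda^{-J}.
\end{equation}
Moreover, set $b=2v_t$, $\LL=\Box-b\p_t$ and $m(t)=e^{\delta(t-T)}$. If $\phi$ vanishes on $\p\Omega$ and near $t=-1$, then
\begin{equation}\label{growth}
m(t)^{-1}\|\phi'(t)\|_2\lesssim\int_{-1}^tm(s)^{-1}\|\LL\phi(s)\|_2\,ds .
\end{equation}
\end{proposition}

\pf{Proposition \ref{pump}} Write $\|\cdot\|_k=\|\cdot\|_{k,1/\lambda}$. Let $\vartheta=0$ near $t\le-2$ and $\vartheta=1$ for $t\ge-1$. Let $\psi_0$ be the forward Dirichlet solution of $\Box\psi_0=\vartheta|\psi_1|^2$. Hardy's inequality gives $\|A^{-1/2}|\psi_1|^2\|_{L^2}\lesssim1$. An integration by parts in Duhamel's formula then shows that $\psi_0$ has uniformly bounded energy. The same holds for its time derivatives, so $\|\psi_0'\|_k\lesssim1$ by \eqref{ell}. Set
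$$v_0=\frac\delta\lambda\Im(e^{i\lambda t}\psi_1)+\frac{\delta^2}2\big(\psi_0+\Re(e^{2i\lambda t}\psi_2)\big).$$
Then $\p_tv_0=\delta V+\delta^2q$ with $\|q\|_k\lesssim1$, and $\Box v_0=\delta^2V^2+O(\lambda^{-\infty})$ for $t\ge-1$.

Starting from $z_0=0$, define forward Dirichlet solutions by
$$\Box z_{j+1}=\vartheta\big(2\delta V(\delta^2q+\p_tz_j)+(\delta^2q+\p_tz_j)^2\big),$$
and put $[z]_k=\sup_{t\le T+1}(\|z'\|_k+\lambda^2\|\Box z\|_k)$. By the energy inequality and \eqref{ell},
$$[z]_k\lesssim\sum_{i\le k}\|(\lambda^{-1}\p_t)^i\Box z\|_{L^1L^2}+\lambda^2\sup_t\|\Box z\|_k .$$
In particular $[z_1]_k\lesssim T\delta^3\lesssim\delta^{3/2}$.

We claim that $[z_{j+1}-z_j]_k\lesssim\delta^{3/2}\eta^{j/2}$ for each fixed $j$ and $k$. We argue by induction on $j$. In the equation for the difference, the term $2\delta V\p_t(z_j-z_{j-1})$ and its time derivatives are estimated in $L^1L^2$ by \eqref{avA}. The other terms are estimated by Sobolev embedding. The result is
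$$[z_{j+1}-z_j]_k\lesssim\big(\eta\delta T+\lambda^2\delta+T\lambda^{n/2}\delta^{3/2}\big)[z_j-z_{j-1}]_{k+n}.$$
Since $\delta T\lesssim\log\lambda$, the factor is $O(\eta^{1/2})$, which proves the claim.

For $v=v_0+z_j$ and $t\ge-1$ we have $\Box v-v_t^2=\Box(z_j-z_{j+1})+O(\lambda^{-\infty})$. So a large fixed $j$ gives the last bound in \eqref{vbounds}. The first two follow from Sobolev embedding.

Finally, suppose that $\LL\phi=0$. Then $\p_t\|\phi'\|_{L^2}^2=2\int b\phi_t^2$. On an interval $I$ of length $\lambda^3$, $\phi$ differs from the free Dirichlet wave with the same data by a relative error $O(\delta\lambda^3)$ in the energy norm. By \eqref{avB}, the energy grows across $I$ by a factor at most $1+2\delta|I|(1+C\eta)$. Hence the propagator from $s$ to $t$ has norm at most $Ce^{\delta(1+C\eta)(t-s)}$. Since $\eta\delta T\to0$, Duhamel's formula gives \eqref{growth}. \qed

\section{Blow-up for the scalar equation}

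Fix $N$. As before, it suffices to produce data which tend to zero in $C^N$. Let $k=2(N+n)$ and $\sigma=1/(20n)$. Take $M=k+2n+5$ in Proposition \ref{pump}, so that $|\p^\alpha v'|\lesssim1/\lambda$ for $|\alpha|<M$. For a large constant $K$, set
$$h=\delta^K,\qquad\mu=h^{(n-3)/2-\sigma},$$
and choose $T\in\frac12+2\mathbb Z$ with $T=(N+2)\delta^{-1}\log(1/h)+O(1)$. Then $m(0)\sim h^{N+2}$.

We write $X\lessapprox Y$ if $X\le CT^{C'}Y$ with $C'$ depending only on $n$ and $N$. Only finitely many such factors will occur, and we fix $K$ so large that all of them are $o(h^{-\sigma/2})$. We measure forcing terms, on the time interval where they are defined, by
$$\|F\|_*=\int m^{-1}\|F\|_{k,h}\,dt+h\sup_tm^{-1}\|F\|_{k,h}.$$
We take $J$ so large that $\mathcal R_v=\Box v-v_t^2$ satisfies $\|\mathcal R_v\|_*\le h^{n/2}$.

We now construct the pulse. Unfold the cavity to $\R_y\times S^{n-1}$, with metric $dy^2+r(y)^2d\omega^2$. Each layer $j\le y\le j+1$ is an isometric copy of $\mathcal S$, and we pull $b$ back to it. The focus will be the point $x_*$ with $y=T$ and $\omega=\e_1$. It lies in the middle of an even layer.

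The geodesic which leaves $x_*$ towards decreasing $y$, with angular momentum $\xi\perp\e_1$, has arc length and position
$$\rho=\int_y^T\frac{dy'}{(1-|\xi|^2r^{-2})^{1/2}},\qquad
\omega=\exp_{\e_1}\Big(\xi\int_y^T\frac{r^{-2}\,dy'}{(1-|\xi|^2r^{-2})^{1/2}}\Big).$$
Restrict to $|\xi|\le2T^{-2}$ and $1/20\le\rho\le T+2$. There $\p\omega/\p\xi$ is close to a multiple of the identity, of size comparable to $\rho$. So $(\rho,\xi)$ are coordinates. In each closed layer they are smooth, and the coordinate change and its inverse have derivatives $\lessapprox1$. We have $|\nabla\rho|=1$ and $\Delta\rho=\p_\rho\log\mathcal J$, where the volume density $\mathcal J\sim\rho^{n-1}$ is continuous across the layers.

Let $\varphi=t-T+\rho$. In each layer,
$$\LL(aF(\varphi))=(\mathcal Ta)F'(\varphi)+(\LL a)F(\varphi),\qquad\mathcal T=2(\p_t-\p_\rho)-\Delta\rho-b .$$
Let $\chi\ge0$ be smooth, supported in the unit ball, and equal to $1$ on the ball of radius $1/2$. For $-1\le t\le T-1/10$, define continuous amplitudes by solving
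\begin{align*}
\mathcal Ta_1&=0,& a_1|_{t=-1}&=m(-1)\chi(T^2\varphi,T^2\xi),\\
\mathcal Ta_2&=(-1)^{\lfloor y\rfloor}a_1^2,& a_2|_{t=-1}&=0
\end{align*}
along the rays on which $\varphi$ and $\xi$ are constant.

The rays in the support stay within $O(1/T)$ of the ray $y=t$, $\omega=\e_1$. By \eqref{cobound} and \eqref{vbounds}, on each of them
$$\frac12\int_s^tb=\delta(t-s)+O(1).$$
Consequently $a_1$ is comparable to $m(t)(T/\rho)^\nu\chi(T^2\varphi,T^2\xi)$. Each ray crosses $O(T)$ walls, all transversally. Differentiating the integral formulas for $a_1$ and $a_2$ therefore gives, in each closed layer,
\begin{equation}\label{amp}
|\p^\alpha a_1|+|\p^\alpha a_2|\lessapprox m(t),\qquad|\alpha|\le k+2 .
\end{equation}

Fix a nonzero $F_1\ge0$ in $C_c^\infty(0,1)$, let $F_2(s)=\int_0^s(F_1')^2$, and put
$$W=h\mu a_1F_1(\varphi/h)+h\mu^2a_2F_2(\varphi/h),\qquad w=\sum_j(-1)^jW_j .$$
Here $W_j$ is the restriction of $W$ to the $j$th layer, regarded as a function on $\mathcal S$. At any time at most two consecutive terms are nonzero. The function $w$ is smooth on $\overline\Omega$ and supported away from the hole. It vanishes on $\p\Omega$ because $W$ is continuous. Also $|(h\p)^\alpha w'|\lessapprox\mu m$ for $|\alpha|\le k$.

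\begin{lemma}\label{residual}
The error $\mathcal R_w=\LL w-w_t^2$ satisfies $\|\mathcal R_w\|_*\lessapprox h^{n/2-3\sigma}$.
\end{lemma}

\pf{Lemma \ref{residual}} The bounds below remain valid after applying $(h\p)^\alpha$, $|\alpha|\le k$. By the transport equations,
$$\LL W_j-(-1)^j(\p_tW_j)^2=h\mu(\LL a_1)F_1+h\mu^2(\LL a_2)F_2-(-1)^j\big((\p_tW_j)^2-(\mu a_1F_1')^2\big).$$
This is $\lessapprox m(h\mu+\mu^3)$ where $0\le\varphi\le h$, and $\lessapprox mh\mu^2$ elsewhere. It contributes $\lessapprox h^{3/2}\mu+h^{1/2}\mu^3+h\mu^2$.

The remaining terms are the products $\p_tW_j\,\p_tW_{j+1}$. They are $\lessapprox m\mu^2$ where both phases lie in $[0,h]$, and $\lessapprox mh\mu^3$ elsewhere. The differentials of the two phases are close to $dt-dr$ and $dt+dr$. So the first region has space-time measure $\lessapprox h^2$, and the Schwarz inequality in $t$ shows that the products contribute $\lessapprox h\mu^2$.

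Finally,
$$h^{3/2}\mu=h^{n/2-\sigma},\qquad h^{1/2}\mu^3=h^{(3n-8)/2-3\sigma},\qquad h\mu^2=h^{n-2-2\sigma}.$$
Each is at most $h^{n/2-3\sigma}$, since $n\ge4$. \qed

\smallskip
Let $\zeta\in C_c^\infty(-1,T-1/10)$ equal $1$ on $[0,T-1/5]$. Let $\vartheta$ vanish near $t=-1$ and equal $1$ for $t\ge0$. We take both with uniformly bounded derivatives. Consider the Dirichlet problem
\begin{equation}\label{zeq}
\LL z=z_t^2+G-\vartheta\mathcal R_v,\qquad G=\zeta(2w_tz_t-\mathcal R_w),
\end{equation}
with $z=0$ near $t=-1$.

\begin{lemma}\label{remainder}
For large $\lambda$, \eqref{zeq} has a smooth solution on $[-1,T+1]$, and
$$\sup_tm^{-1}\|z'\|_{k,h}+\|G\|_*\lesssim h^{n/2-4\sigma}.$$
\end{lemma}

\pf{Lemma \ref{remainder}} We argue by continuity. Assume that on $[-1,t_0]$
\begin{align*}
X&:=\sup m^{-1}\|z'\|_{k,h}\le h^{n/2-4\sigma},\\
I&:=\sum_{j\le k/2}\|(h\p_t)^jz_t\|_{L^1L^\infty}\le h^\sigma .
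\end{align*}
Apply \eqref{growth} to $(h\p_t)^jz$ for $j\le k$, and then use \eqref{ell}. The commutators with $b$ contribute $hX$. The term $w_tz_t$ contributes $\mu X$. The term $z_t^2$ contributes $IX$ to the integral and, by Sobolev embedding, $h^{1-n/2}X^2$ to the last term of \eqref{ell}. Thus
$$X\lessapprox h^{n/2-3\sigma}+(h+\mu+I+h^{1-n/2}X)X\lesssim h^{n/2-3\sigma},$$
which improves the first assumption.

For the second we use the Strichartz estimates of Blair, Smith and Sogge \cite[Theorem 1.1]{BSS}. For $n\ge4$, on a compact manifold with boundary, they bound the local in time $L^pL^q$ norm of a Dirichlet wave by its $H^1\times L^2$ data whenever $p>2$, $2\le q<\infty$, $\frac1p+\frac nq=\frac n2-1$ and $\frac1p+\frac1q\le\frac12$. We take $p=n$, which is admissible. Combining this with the free Strichartz estimate by a partition of unity, we get on time intervals of length at most one
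$$\|\phi\|_{L^nL^q(\Omega)}\lesssim\|\phi'\|_{L^\infty L^2}+\|\Box\phi\|_{L^1L^2}.$$
For $\phi=(h\p_t)^jz_t$ with $j\le k/2$, the right side is $\lessapprox h^{n/2-1-4\sigma}$. The rescaled Gagliardo--Nirenberg inequality gives
$$\|\phi\|_\infty^2\lesssim h^{-n/q}\|\phi\|_q\cdot h^{-n/2}\|\phi\|_{n,h}.$$
Summing over unit intervals, we obtain $I\lessapprox h^{1/(2n)-4\sigma}=h^{6\sigma}$. This improves the second assumption, so the solution extends to $T+1$. The bound for $G$ follows from Lemma \ref{residual}. \qed

\smallskip
\pf{Theorem \ref{scalar}} By \eqref{zeq}, $u=v+w+z$ is a smooth Dirichlet solution of $\Box u=u_t^2$ for $0\le t\le T-1/5$. Its data at $t=0$ are therefore compatible. They are supported in $|x|\le5$. They tend to zero in $C^N$ by \eqref{vbounds}, \eqref{amp} and Lemma \ref{remainder}, since $m(0)\sim h^{N+2}$.

Suppose that $u$ extends smoothly to time $T+1$. Then $U=u-v-z$ satisfies
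\begin{equation}\label{Ueq}
\LL U=U_t^2+2z_tU_t-G\ge\tfrac12U_t^2-2z_t^2-|G|,
\end{equation}
and $U=w$ for $0\le t\le T-1/5$. From now on we work where $t\ge T-2/5$ and $\rho=|x-x_*|\le2/5$. This is a Euclidean ball inside the cavity, in which $w=W$. Both $W$ and $G$ vanish in the backward cone $\varphi=t-T+\rho\le0$. By uniqueness, so does $U$. All the integrals below are taken over $0\le\varphi\le h$.

We construct a positive approximate solution for the adjoint $\LL^*=\Box+\p_t(b\,\cdot)$. Let
$$g_j=\frac{(h-\varphi)_+^{j+2}}{h^2(j+2)!},\qquad\Psi=\sum_{j=0}^n\gamma_jg_j,\qquad\mathcal T^*=2(\p_t-\p_\rho)-\frac{n-1}\rho+b .$$
Define the coefficients by $\mathcal T^*\gamma_0=0$ and $\mathcal T^*\gamma_j=\LL^*\gamma_{j-1}$, with $\gamma_0=1$ and $\gamma_j=0$ for $j\ge1$ on $\rho=1/3$. Since $\p_\varphi g_j=-g_{j-1}$, we have $\LL^*\Psi=(\LL^*\gamma_n)g_n$.

Use $\varphi$ and polar coordinates about $x_*$ as variables. The transport equations are then ordinary differential equations in $\rho$. By induction, $\gamma_0\sim\rho^{-\nu}$ and $\gamma_j=O(\rho^{-\nu-j})$, and the latter bound is preserved by $\rho\p_\rho$, $\p_\varphi$ and angular derivatives. So if $C_1$ is a large constant and $C_1h\le\rho\le1/3$, then
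\begin{equation}\label{Psi}
\begin{gathered}
\Psi\sim\rho^{-\nu}g_0,\qquad|\LL^*\Psi|\lesssim\rho^{-\nu-n-2}g_n,\\
\p_\rho\Psi=-\gamma_0g_{-1}+O(\rho^{-\nu-1}g_0),
\end{gathered}
\end{equation}
where the last derivative is taken at fixed $t$.

Let $\kappa(\rho)$ increase from $0$ to $1$ on $[C_1h,2C_1h]$, equal $1$ up to $\rho=1/4$, and decrease to $0$ on $[1/4,1/3]$. By taking a fourth power, we arrange that $h|\kappa'|+h^2|\kappa''|\lesssim\kappa^{1/2}$. Since $U$ vanishes for $\varphi\le0$ and $\Psi$ vanishes to second order at $\varphi=h$,
\begin{equation}\label{test}
\iint\kappa\Psi\,\LL U=\iint U\big(\kappa\LL^*\Psi-2\kappa'\p_\rho\Psi-(\Delta\kappa)\Psi\big).
\end{equation}

Consider first the left side. By Lemma \ref{remainder},
$$\iint\kappa\Psi z_t^2\lesssim h^{-\nu}h^{n-8\sigma}\le h^\nu .$$
On the support of $G$ we have $\rho\ge1/10$, so $\iint\kappa\Psi|G|\lesssim h^{n/2-4\sigma}\le h^\nu$. By \eqref{Ueq}, the left side of \eqref{test} is at least
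$$\frac12\iint\kappa\Psi U_t^2-Ch^\nu .$$

Next consider the right side where $\rho\ge1/4$. There $U=W$, and the bracket equals $2\kappa'\gamma_0g_{-1}+O(1)$ with $\kappa'\le0$. The amplitude $a_1$ is nonnegative, and it is bounded below on a solid angle comparable to $T^{-2(n-1)}$. Since $h\mu=h^{\nu-\sigma}$, this region contributes at most
$$-cT^{-2(n-1)}h\mu+CT^{C'}h\mu(\mu+h)\le-h^{\nu-\sigma/2}.$$

Where $\rho\le1/4$, \eqref{Psi} bounds the bracket by $C\kappa^{1/2}\rho^{-\nu}h^{-1}(h/\rho)^{n+2}g_{-1}$. At fixed $x$ we have $|U|\le\int_0^\varphi|U_t|$ and $\int_\varphi^hg_{-1}=g_0$. Hence this region contributes at most
\begin{align*}
&C\iint|U_t|\kappa^{1/2}\rho^{-\nu}h^{-1}(h/\rho)^{n+2}g_0\\
&\qquad\le\frac12\iint\kappa\Psi U_t^2+Ch^{-1}\int_{C_1h}^\infty\rho^\nu(h/\rho)^{2n+4}\,d\rho\\
&\qquad\le\frac12\iint\kappa\Psi U_t^2+Ch^\nu .
\end{align*}

Inserting the three estimates into \eqref{test} gives $h^{\nu-\sigma/2}\le Ch^\nu$. This is false for large $\lambda$. So the lifespan of $u$ is at most $T+1$, and the theorem is proved. \qed

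\begin{thebibliography}{99}

\bibitem{AZ} J. Anderson and S. Zbarsky, \emph{Stability and instability of traveling wave solutions to nonlinear wave equations}, arXiv:2008.05006.

\bibitem{BCPS} G. Benomio, A. C\'ardenas-Avenda\~no, F. Pretorius and A. Sullivan, \emph{On turbulence for spacetimes with stable trapping}, arXiv:2411.17445.

\bibitem{BSS} M. Blair, H. Smith and C. Sogge, \emph{Strichartz estimates for the wave equation on manifolds with boundary}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).

\bibitem{Burq} N. Burq, \emph{D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel}, Acta Math. 180 (1998).

\bibitem{CV} F. Cardoso and G. Vodev, \emph{Uniform estimates of the resolvent of the Laplace--Beltrami operator on infinite volume Riemannian manifolds II}, Ann. Henri Poincar\'e 3 (2002).

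\bibitem{CR} F. Colombini and J. Rauch, \emph{Smooth localized parametric resonance for wave equations}, J. Reine Angew. Math. 616 (2008).

\bibitem{Grenier} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).

\bibitem{Hayashi} N. Hayashi, \emph{Global existence of small solutions to quadratic nonlinear wave equations in an exterior domain}, J. Funct. Anal. 131 (1995).

\bibitem{HM} J. Helms and J. Metcalfe, \emph{Almost global existence for 4-dimensional quasilinear wave equations in exterior domains}, arXiv:1402.4873.

\bibitem{Ikawa} M. Ikawa, \emph{Decay of solutions of the wave equation in the exterior of several convex bodies}, Ann. Inst. Fourier 38 (1988).

\bibitem{John} F. John, \emph{Blow-up for quasi-linear wave equations in three space dimensions}, Comm. Pure Appl. Math. 34 (1981).

\bibitem{KSS1} M. Keel, H. Smith and C. Sogge, \emph{Global existence for a quasilinear wave equation outside of star-shaped domains}, J. Funct. Anal. 189 (2002).

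\bibitem{KSS2} M. Keel, H. Smith and C. Sogge, \emph{Almost global existence for some semilinear wave equations}, J. Anal. Math. 87 (2002).

\bibitem{KM} C. Kehle and G. Moschidis, \emph{Weakly turbulent dynamics on Schwarzschild-AdS black hole spacetimes}, arXiv:2604.12118.

\bibitem{Keir} J. Keir, \emph{Slowly decaying waves on spherically symmetric spacetimes and an instability of ultracompact neutron stars}, arXiv:1404.7036.

\bibitem{Klainerman} S. Klainerman, \emph{Global existence for nonlinear wave equations}, Comm. Pure Appl. Math. 33 (1980).

\bibitem{Metcalfe} J. Metcalfe, \emph{Global existence for semilinear wave equations exterior to nontrapping obstacles}, Houston J. Math. 30 (2004).

\bibitem{MS1} J. Metcalfe and C. Sogge, \emph{Hyperbolic trapped rays and global existence of quasilinear wave equations}, Invent. Math. 159 (2005).

\bibitem{MS2} J. Metcalfe and C. Sogge, \emph{Global existence for Dirichlet-wave equations with quadratic nonlinearities in high dimensions}, Math. Ann. 336 (2006); arXiv:math/0404420.

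\bibitem{ST} Y. Shibata and Y. Tsutsumi, \emph{On a global existence theorem of small amplitude solutions for nonlinear wave equations in an exterior domain}, Math. Z. 191 (1986).

\bibitem{Stefanov} P. Stefanov, \emph{Resonances near the real axis imply existence of quasimodes}, C. R. Acad. Sci. Paris S\'er. I Math. 330 (2000).

\bibitem{Vainberg} B. Vainberg, \emph{Asymptotic Methods in Equations of Mathematical Physics}, Gordon and Breach, 1989.

\bibitem{Vodev} G. Vodev, \emph{Semi-classical resolvent estimates and regions free of resonances}, Math. Nachr. 287 (2014).

\end{thebibliography}

\end{document}
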